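\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks,citecolor=blue,linkcolor=blue}

\title{K\"ahler Groups Have Semistable Fundamental Group at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{\addvspace{12pt}\noindent{\bf Proof:}}{
$\Box$\par\addvspace{12pt}}
\newcounter{definitionnum}
\newenvironment{definition}{\addvspace{12pt}\refstepcounter{definitionnum}
\noindent{\bf Definition \arabic{definitionnum}.}}{\par\addvspace{12pt}}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact K\"ahler manifold and $\Gamma$ its fundamental group. We prove that $\Gamma$ has semistable fundamental group at $\infty$. In particular $H^2(\Gamma;\mathbb Z\Gamma)$ is free abelian. This consequence was previously known for projective manifolds with holomorphically convex universal cover. We also prove semistability for every finitely presented quotient of $\Gamma$, unless the quotient map virtually factors through a fibration of $M$ over a curve, and for the fundamental group of every normal complex projective variety.
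\end{abstract}

\section{Introduction}\label{Intro}

This paper concerns the topology at infinity of {\it K\"ahler groups}, the fundamental groups of compact K\"ahler manifolds. A connected locally finite complex has {\it semistable fundamental group at $\infty$} when proper rays that determine the same end are always properly homotopic. A finitely presented group $G$ is said to have this property, or simply to be {\it semistable}, when the universal cover of a finite complex with fundamental group $G$ has it. The central problem of the subject dates from the early 1980s.

\begin{conjecture}\label{Conj}
Every finitely presented group has semistable fundamental group at $\infty$.
\end{conjecture}

If $G$ is semistable then $H^2(G;\mathbb ZG)$ is free abelian \cite{GM85}. Whether this cohomology group is free abelian for all finitely presented $G$ is an older question, attributed to H. Hopf. Conjecture \ref{Conj} is known for word hyperbolic groups \cite{BM91,Bow99,Sw96}, for cocompactly cubulated groups \cite{Sh}, and for many extensions and graphs of groups \cite{M83,MT92}. M. Haulmark and M. Mihalik proved the following combination theorem.

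\begin{theorem}\label{HM} (\cite{HM21})
A finitely presented group that is hyperbolic relative to finitely many finitely generated semistable subgroups is semistable.
\end{theorem}

Each of these results begins with a curvature condition or a decomposition of the group. A general K\"ahler group comes with neither. The closest earlier work on K\"ahler groups is that of I. Biswas and M. Mj \cite{BMj}. They prove the homological form of the conjecture for fundamental groups of projective manifolds whose universal cover is holomorphically convex. By \cite{EKPR} this includes the projective groups that are linear. The Shafarevich conjecture predicted that the universal cover is always holomorphically convex, but a counterexample has recently been announced \cite{OAI}. Our main theorem makes no convexity or linearity assumption, and it gives semistability of the fundamental group at $\infty$, not only of first homology.

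\begin{theorem}\label{Main} {\bf (Main)}
If $M$ is a compact K\"ahler manifold then $\pi_1(M)$ has semistable fundamental group at $\infty$.
\end{theorem}

The proof applies to quotients as well. A {\it fibration} of $M$ is a surjective holomorphic map with connected fibers from $M$ to a compact Riemann surface. Its {\it fiber group} is the image in $\pi_1(M)$ of the fundamental group of a smooth fiber. This is a finitely generated normal subgroup, and the quotient by it is the fundamental group of a closed $2$-orbifold (see \cite{Py}). An epimorphism $\rho:\pi_1(M)\to G$ {\it virtually factors through a curve} if $G$ has a subgroup $G_1$ of finite index such that the cover of $M$ with fundamental group $\rho^{-1}(G_1)$ has a fibration whose fiber group has finite image in $G$.

\begin{theorem}\label{Quot}
Suppose $M$ is a compact K\"ahler manifold and $\rho:\pi_1(M)\to G$ is an epimorphism onto a finitely presented group. Then $G$ is semistable or $\rho$ virtually factors through a curve.
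\end{theorem}

\begin{corollary}\label{Cor}
A group $G$ is semistable, and so $H^2(G;\mathbb ZG)$ is free abelian, in each of the following cases.
\begin{enumerate}
\item $G$ is finitely presented and is a quotient of a K\"ahler group that has no finite index subgroup mapping onto a closed surface group of genus at least $2$.
\item $G$ is the fundamental group of a normal complex projective variety.
\item $G$ is finitely presented and hyperbolic relative to finitely many K\"ahler groups.
\end{enumerate}
\end{corollary}

We do not settle Conjecture \ref{Conj} in general. Every finitely presented group is a quotient of a surface group, and every finitely presented group is the fundamental group of an irreducible projective variety \cite{Si11}. So removing the second alternative from Theorem \ref{Quot}, or the word ``normal'' from Corollary \ref{Cor}, would amount to proving the whole conjecture.

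We treat semistability as an extension problem. Given a covering space of a neighborhood of infinity, and a section defined very far out, one must extend the section to a neighborhood of infinity that does not depend on the covering. We replace the section by a harmonic function on the covering space, and show that a uniform bound on its energy is enough. If there is no such bound, rescaling produces an equivariant harmonic map $H$ to a Hilbert space. The key step is to feed $H$ back into the problem. When $H$ has complex rank at least two, the functions that are harmonic for the weight $\exp\sqrt{1+\|H\|^2}$ do have uniformly bounded energy. This needs only positivity on one open set, and $H$ need not be proper. When $H$ has rank one, we find either a fibration or a second map that raises the rank.

Several ingredients have precedents. Harmonic functions were used to count the ends of K\"ahler groups in \cite{Gr89,ABR}. The Bochner--Hartogs dichotomy of T. Napier and M. Ramachandran \cite{NR16} is an analogous extension theorem for holomorphic functions. Harmonic maps to Hilbert space were obtained by rescaling by N. Mok \cite{Mok} and by N. Korevaar and R. Schoen \cite{KS97}. Our Bochner identity is a weighted form of Y.-T. Siu's \cite{Siu}, and its positivity condition is that of H. Grauert and O. Riemenschneider \cite{GR70}. The treatment of rank one maps is modeled on work of T. Delzant and P. Py \cite{DP12}, and the idea of passing to another local field is taken from \cite{Ti72,CS08}.

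In Section \ref{Red} we dispose of the groups for which a fibration settles the matter. Section \ref{SB} restates semistability in terms of sections. Section \ref{Harm} proves the energy criterion and constructs $H$. The weighted estimate is in Section \ref{Boch}, and rank one maps are studied in Section \ref{One}. The results above are deduced in Section \ref{MThm}.

\section{A Reduction to the Non-Fibered Case}\label{Red}

Throughout, $M$ is a compact connected K\"ahler manifold of complex dimension $n$, $\Gamma=\pi_1(M)$, and $\rho:\Gamma\to G$ is an epimorphism onto a finitely presented group. Semistability is a quasi-isometry invariant \cite{Br93}. Virtually abelian groups and closed $2$-orbifold groups are semistable, being quasi-isometric to a Euclidean space or to the hyperbolic plane. We use three known theorems.

\begin{theorem}\label{Normal} (\cite{M83})
A finitely presented group with an infinite finitely generated normal subgroup of infinite index is semistable.
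\end{theorem}

\begin{theorem}\label{GS} (\cite{GS92}, see also \cite{Py})
Suppose $\Gamma$ acts minimally on a tree and preserves no vertex, end or line. Then $M$ has a fibration whose fiber group acts trivially on the tree.
\end{theorem}

\begin{theorem}\label{NR} (\cite{NR01}, see also \cite{De10})
If the kernel of an epimorphism $\Gamma\to\mathbb Z$ is not finitely generated, then it contains the fiber group of a fibration of $M$.
\end{theorem}

\begin{proposition}\label{Reduce}
Suppose $\rho$ does not virtually factor through a curve. Then $G$ is semistable, or all of the following hold.

{\rm (H1)} $G$ is $1$-ended and $n\geq 2$.

{\rm (H2)} No finite index subgroup of $G$ maps onto $\mathbb Z$.

{\rm (H3)} For every fibration of $M$, the image of the fiber group has finite index in $G$.
\end{proposition}

\begin{proof}
Assume $G$ is not semistable. Then $G$ is neither finite nor $2$-ended. If $G$ had infinitely many ends, Stallings' theorem would give an action as in Theorem \ref{GS} with finite edge stabilizers, and some fiber group would have finite image in $G$. So $G$ is $1$-ended. If $n=1$, the identity of $M$ is a fibration with trivial fiber group. So (H1) holds.

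Let $G_1$ have finite index in $G$, and let $M_1$ be the corresponding cover of $M$. For any fibration of $M_1$, the image of the fiber group is a finitely generated normal subgroup of $G_1$. It is infinite by hypothesis, so it has finite index by Theorem \ref{Normal}. Taking $G_1=G$ gives (H3). Now suppose $\lambda:G_1\to\mathbb Z$ is onto. By what we have just shown, $\ker(\lambda\rho)$ contains no fiber group, so it is finitely generated by Theorem \ref{NR}. Hence $\ker\lambda$ is finitely generated. It is infinite because $G$ is $1$-ended, and this contradicts Theorem \ref{Normal}. So (H2) holds.
\end{proof}

{\it In Sections \ref{SB}--\ref{One} we assume} (H1), (H2) {\it and} (H3).

\section{Semistability Background}\label{SB}

Let $X$ be the cover of $M$ with deck group $G$, with the lifted K\"ahler metric. Triangulate $M$ smoothly. As $G$ is finitely presented, we can attach finitely many $2$-cells to $M$ along edge loops to obtain a complex with fundamental group $G$. Let $Y$ be its universal cover. Then $X\subset Y$, and $X$ contains the $1$-skeleton $Y^1$.

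For a finite set $F$ of vertices, consider the union of the closed cells of $Y$ that miss $F$. Let $U_F$ be its unique unbounded component, and let $U_F^1$ be the $1$-skeleton of $U_F$. The sets $U_F$ are cofinal among the neighborhoods of infinity. The group $G$ is semistable if and only if the inverse system of the groups $\pi_1(U_F)$, based along a proper ray, satisfies the Mittag-Leffler condition (\cite{G}, \S 16.1).

\begin{definition}
An {\it $F$-cover} is a pair $(W,s)$, where $W\to U_F$ is a connected covering space and $s$ is a section of it over $U_{F''}$, for some finite set $F''\supset F$.
\end{definition}

\begin{lemma}\label{ML}
Suppose that for every $F$ there is a finite set $F'\supset F$ such that every $F$-cover $(W,s)$ has a section over $U^1_{F'}$ that agrees with $s$ at all but finitely many vertices. Then $G$ is semistable.
\end{lemma}

\begin{proof}
Let $F''\supset F'$ be finite and let $x$ be a vertex of $U_{F''}$. Let $P$ be the image of $\pi_1(U_{F''},x)$ in $\pi_1(U_F,x)$, and let $W$ be the covering with fundamental group $P$. There is a section $s$ over $U_{F''}$ through the base point of $W$. The section over $U^1_{F'}$ given by the hypothesis agrees with $s$ on the infinite connected graph $U^1_{F''}$. Hence every edge loop of $U_{F'}$ at $x$ lifts to a loop at the base point, and so represents an element of $P$. Thus $\pi_1(U_{F'},x)$ and $\pi_1(U_{F''},x)$ have the same image in $\pi_1(U_F,x)$. This is the Mittag-Leffler condition.
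\end{proof}

Our estimates will bound the number of vertices where a section breaks down, but not their position. The next lemma shows that this suffices.

\begin{lemma}\label{Cluster}
Given $F$ and an integer $N$, there is a finite set $F'\supset F$ with the following property. Suppose $T\supset F$ has at most $N$ vertices and $\sigma$ is a section over $U^1_T$ of a covering $W\to U_F$. Then $W$ has a section over $U^1_{F'}$ that agrees with $\sigma$ at all but finitely many vertices.
\end{lemma}

\begin{proof}
Let $V(x,r)$ be the set of vertices within $r$ edges of the vertex $x$. Let $C(x,r)$ be the finite set of vertices not in $U_{V(x,r)}$, and let $\partial C(x,r)$ be the set of other vertices adjacent to it. Since $Y$ is $1$-ended, simply connected and cocompact, there are numbers $r<R_1(r)<R(r)$, independent of $x$, such that:

(a) $C(x,r)\cup\partial C(x,r)\subset V(x,R_1)$;

(b) any two vertices of $\partial C(x,r)$ are joined by an edge path with vertices in $V(x,R_1)-C(x,r)$;

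(c) edge loops with vertices in $V(x,R_1)$ are null-homotopic in the subcomplex spanned by $V(x,R)$.

Fix a vertex $x_0$, choose $r_0$ with $F\subset V(x_0,r_0)$, and set $r_{i+1}=r_i+2R(r_i)$. We show that $F'=V(x_0,r_N)$ works.

Begin with the centers $T\cup\{x_0\}$ and the radius $r_0$. If the current radius is $r_i$ and two centers are within $2R(r_i)$ of each other, discard one that is not $x_0$ and pass to the radius $r_{i+1}$. After at most $N$ steps we have a radius $r\leq r_N$ and centers $x_0,\dots,x_k$ such that the sets $V(x_i,r)$ cover $T$ and the sets $V(x_i,R(r))$ are disjoint. Put $C_i=C(x_i,r)$. By (b), the infinite graph spanned by the vertices outside $\bigcup C_i$ is connected. It misses $T$, so $\sigma$ is defined on it.

For $i\geq1$, the subcomplex spanned by $V(x_i,R)$ misses $C_0$ and so lies in $U_F$. By (c), $W$ is trivial over the graph spanned by $V(x_i,R_1)$. By (b), the values of $\sigma$ on $\partial C_i$ lie in a single sheet. Use this sheet to define the section on $C_i$ and on the edges that meet $C_i$. The result is a section over $U^1_{V(x_0,r)}$, which contains $U^1_{F'}$.
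\end{proof}

We also need the Sobolev inequality of N. Varopoulos (\cite{VSC}, Chapter VI). It holds for every infinite finitely generated group that is not virtually $\mathbb Z$ or $\mathbb Z^2$, and so holds for $G$ by (H2). It gives a constant $C$ such that every finitely supported function $\delta$ on the vertices of $Y$ satisfies
\begin{equation}\label{Sob}
\Big(\sum_x|\delta(x)|^6\Big)^{1/3}\leq C\sum_{\text{edges }[x,y]}|\delta(x)-\delta(y)|^2 .
\end{equation}

\section{Harmonic Functions on Covers}\label{Harm}

Fix a finite set $F$. Choose a closed domain $X'\subset X\cap U_F$ with smooth boundary and with relatively compact complement in $X$. Choose a compact set $K\subset X$ whose interior contains the closure of $X-X'$. Fix $o\in X$, and let $B_r$ be the open metric ball of radius $r$ about $o$ in $X$.

Since $Y$ is simply connected, the loops of $B_r$ are null-homotopic in a fixed finite subcomplex of $Y$. So there are finite sets $Q_r\subset G$, increasing with $r$, such that for $g\notin Q_r$ the ball $gB_r$ misses $K$ and all its loops are null-homotopic in $U_F$. In particular, {\it every $F$-cover is trivial over $gB_r$ when $g\notin Q_r$.}

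Given an $F$-cover $(W,s)$, let $p:Z\to X'$ be its restriction to $X'$. Functions and forms on $X$ are pulled back to $Z$ without change of notation. The manifold with boundary $Z$ is complete and has countably many components. Hence it carries compactly supported Lipschitz functions $0\leq\zeta_j\leq1$ with $|d\zeta_j|\leq 1/j$ and $\zeta_j\to1$ pointwise. For a function $v$ on $Z$ and a set $A\subset X'$, write
$$E(v;A)=\int_{p^{-1}(A)}|dv|^2,\qquad E(v)=E(v;X-K).$$
Call a Lipschitz function on $Z$ {\it admissible} if, outside a compact subset of $Z$, it equals the characteristic function of the image of $s$. Such functions exist: cut off that characteristic function by a function on $X$. Call $v$ {\it normalized} if $\sum_{z\in p^{-1}(x)}v(z)^2\leq1$ for all $x$.

\begin{lemma}\label{Exist}
Let $\psi\geq0$ be a smooth function on $X$. For each $F$-cover there is a smooth normalized function $u$ on the interior of $Z$ such that:

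(1) $d(e^\psi*du)=0$ and $\int_Z|du|^2e^\psi<\infty$;

(2) there are normalized admissible functions $v_j$ with $\int_Z|dv_j-du|^2\to0$;

(3) for each compact set $A$ in the interior of $X'$, $E(u;A)$ is bounded by a constant that depends only on $A$ and $\psi$.
\end{lemma}

\begin{proof}
Take a sequence $v_j$ that minimizes $\int_Z|dv|^2e^\psi$ among admissible functions. The values of $v_j$ on a fiber form a vector in $\ell^2(p^{-1}(x))$. Radial retraction of this space onto its unit ball is $1$-Lipschitz. Applying it in each fiber preserves admissibility and does not increase the integral, so we may take $v_j$ normalized. The admissible functions form an affine space, so $dv_j$ is Cauchy in $L^2(e^\psi)$ by the parallelogram law. As $|v_j|\leq1$, a subsequence converges in $W^{1,2}_{loc}$, and almost everywhere, to a function $u$. It is a weak solution of the equation in (1), hence smooth, and it is normalized by Fatou's lemma. This gives (1), and (2) follows because $e^\psi\geq1$.

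Let $\chi\geq 0$ be a smooth function with compact support in the interior of $X'$, equal to $1$ on $A$. Testing the equation against $(\chi\zeta_j)^2u$ gives
$$\int_Z(\chi\zeta_j)^2|du|^2e^\psi\leq4\int_Z|d(\chi\zeta_j)|^2u^2e^\psi\leq4\int_X(|d\chi|+\chi)^2e^\psi ,$$
where the last step uses that $u$ is normalized. Let $j\to\infty$ to obtain (3).
\end{proof}

We choose one such $u$ for each $\psi$ and each $F$-cover, and call it the {\it $\psi$-potential} of the cover.

\begin{theorem}\label{Crit}
Suppose that for each $F$ there is a function $\psi$ such that the energies $E(u)$ of the $\psi$-potentials of all $F$-covers are bounded. Then $G$ is semistable.
\end{theorem}

\begin{proof}
Fix $F$. Constants in this proof do not depend on the $F$-cover. By Lemma \ref{Exist}(2), each $F$-cover carries a normalized admissible function $v$ with $E(v)$ at most a constant $E_0$.

Write $B(x,r)$ for metric balls in $X$. Choose $r$ so that every edge of $Y$ lies within distance $r-2$ of each of its endpoints. Choose a finite set $T_0\supset F$ so that, for each vertex $x\notin T_0$, the ball $B(x,r)$ misses $K$ and all $F$-covers are trivial over it. For such $x$ define $a_x\in\ell^2(p^{-1}(x))$ by letting $a_x(z)$ be the average of $v$ on the sheet over $B(x,1)$ that contains $z$. Then $\|a_x\|\leq1$. For all but finitely many $x$, the vector $a_x$ is the standard basis vector at $s(x)$.

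Let $[x,y]$ be an edge with endpoints outside $T_0$, and identify the fibers over $x$ and $y$ by lifting the edge. Applying the Poincar\'e inequality on each sheet over $B(x,r)$ and summing gives $\|a_x-a_y\|^2\leq C_1E(v;B(x,r))$. These balls overlap boundedly, so
\begin{equation}\label{Disc}
\sum_{[x,y]}\|a_x-a_y\|^2\leq C_2 ,
\end{equation}
the sum being over all such edges.

Let $\delta(x)$ be the distance from $a_x$ to the set of standard basis vectors, and put $\delta=0$ on $T_0$. This function is finitely supported and at most $2$, and $|\delta(x)-\delta(y)|\leq\|a_x-a_y\|$ on the edges in (\ref{Disc}). By (\ref{Sob}), the sum $\sum\delta(x)^6$ is bounded.

Let $T$ consist of $T_0$, the vertices with $\delta(x)\geq1/4$, and the endpoints of the edges with $\|a_x-a_y\|\geq1/4$. The size of $T$ is bounded. For $x\notin T$, let $\sigma(x)$ be the unique point of $p^{-1}(x)$ whose basis vector is within $1/4$ of $a_x$. Distinct basis vectors are at distance $\sqrt2>3/4$. So if $[x,y]$ is an edge with $x,y\notin T$, its lift at $\sigma(x)$ ends at $\sigma(y)$. Thus $\sigma$ is a section over $U^1_T$, and it agrees with $s$ at all but finitely many vertices. Apply Lemmas \ref{Cluster} and \ref{ML}.
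\end{proof}

\begin{definition}
An {\it equivariant harmonic map} is a smooth harmonic map $H:X\to\mathcal H$ to a separable real Hilbert space, equivariant for an action of $G$ on $\mathcal H$ by affine isometries. We write $H_j$ for its coordinates in an orthonormal basis.
\end{definition}

\begin{proposition}\label{Limit}
Suppose that for some $F$ the energies of the $0$-potentials of the $F$-covers are unbounded. Then there is a non-constant equivariant harmonic map.
\end{proposition}

\begin{proof}
Let $u_k$ be $0$-potentials on $p_k:Z_k\to X'$ with $E_k=E(u_k)\to\infty$. Put $\mathcal H_k=\ell^2(p_k^{-1}(Go\cap X'))$. Suppose $z$ lies over $go$ with $g\notin Q_r$, and $x\in B_r$. Let $z\cdot x$ be the point over $gx$ in the sheet over $gB_r$ that contains $z$. Define $H_{k,r}:B_r\to\mathcal H_k$ by giving it the $z$-coordinate
$$E_k^{-1/2}\big(u_k(z\cdot x)-u_k(z)\big)$$
for such $z$, and the coordinate $0$ for all other $z$. Its coordinates are harmonic, it vanishes at $o$, and
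$$\int_{B_r}\|dH_{k,r}\|^2=E_k^{-1}\sum_{g\notin Q_r}E(u_k;gB_r)$$
is at most the multiplicity of the family $\{gB_r\}$. By interior estimates, summed over the coordinates, the maps $H_{k,r}$ are Lipschitz on compact subsets of $B_r$, uniformly in $k$. Since $u_k$ is normalized, $\|H_{k,r}-H_{k,r'}\|^2\leq4|Q_{r'}|/E_k$ on $B_r$ whenever $r<r'$.

Fix a non-principal ultrafilter. The limits of the $H_{k,r}$ fit together to give a locally Lipschitz map $H$ from $X$ to the Hilbert space ultraproduct of the $\mathcal H_k$. The inner product of $H$ with a fixed vector is a locally uniform limit of harmonic functions. So $H$ is harmonic, and hence smooth.

Next we show that $\|H(\gamma x)-H(\gamma y)\|=\|H(x)-H(y)\|$ for $\gamma\in G$. Choose a path $\ell$ from $x$ to $y$, and $r$ so that $\ell$ and $\gamma\ell$ lie in $B_r$. Then $E_k\|H_{k,r}(x)-H_{k,r}(y)\|^2$ is a sum over $g\notin Q_r$. Its $g$-th term is the sum, over all lifts of $g\ell$, of the squared difference of the values of $u_k$ at the two ends of the lift. Each term is at most $4$. The corresponding sum for $\gamma x$ and $\gamma y$ has the same terms, with at most $2|Q_r|$ exceptions. Divide by $E_k$ and take the limit. It follows that $G$ acts isometrically on $H(X)$. The action extends to the closed affine hull $\mathcal H$ of $H(X)$, which is a separable Hilbert space.

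Finally choose $r$ with $GB_r=X$. The sets $gB_r$ with $g\notin Q_{3r}$ cover $X-K$ outside a fixed compact set. By Lemma \ref{Exist}(3), $\int_{B_r}\|dH_{k,3r}\|^2\geq1-o(1)$. If $H$ were constant, then $H_{k,3r}$ would tend to $0$ uniformly on $B_{2r}$ along the ultrafilter. Interior estimates would then force these integrals to tend to $0$. So $H$ is not constant.
\end{proof}

\section{A Weighted Bochner Inequality}\label{Boch}

Let $\omega$ be the K\"ahler form and put $\Omega=\omega^{n-2}/(n-2)!$. The complex structure $J$ acts on $1$-forms by $J\,dx=dy$ and $J\,dy=-dx$, where $x+iy$ is a holomorphic coordinate. It acts multiplicatively on $2$-forms, and so fixes the $(1,1)$-forms. For a function $u$, put $d^cu=J\,du$. We use two standard identities:
$$*du=d^cu\wedge\frac{\omega^{n-1}}{(n-1)!},\qquad *\beta=-J\beta\wedge\Omega\quad\text{if }\beta\wedge\omega^{n-1}=0,$$
where $\beta$ is a real $2$-form.

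Let $\alpha$ be a semipositive $(1,1)$-form with eigenvalues $a_1\geq\dots\geq a_n\geq0$. In a unitary frame with $\alpha=\sum a_j\,dx_j\wedge dy_j$ and $du=\sum(p_j\,dx_j+q_j\,dy_j)$,
\begin{equation}\label{Eig}
\alpha\wedge du\wedge d^cu\wedge\Omega=\sum_k\Big(\sum_{j\neq k}a_j\Big)(p_k^2+q_k^2)\,dV\ \geq\ a_2|du|^2\,dV .
\end{equation}

\begin{lemma}\label{Bochner}
Let $u$ and $\psi$ be smooth real functions on a K\"ahler manifold of dimension $n\geq2$, with $d(e^\psi*du)=0$. Put $\beta=dd^cu+d\psi\wedge d^cu$. Then
\begin{equation}\label{Id}
d(e^\psi d^cu\wedge*\beta)=e^\psi\big(|\beta|^2\,dV+dd^c\psi\wedge du\wedge d^cu\wedge\Omega\big).
\end{equation}
Consequently, for every compactly supported Lipschitz function $\chi$,
\begin{equation}\label{Ineq}
\int\chi^2e^\psi\,dd^c\psi\wedge du\wedge d^cu\wedge\Omega\ \leq\ \int|d\chi|^2|du|^2e^\psi\,dV .
\end{equation}
\end{lemma}

\begin{proof}
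We have $d(e^\psi d^cu)=e^\psi\beta$, so the equation for $u$ says that $\beta\wedge\omega^{n-1}=0$. Therefore
$$*\beta=-J\beta\wedge\Omega=-(dd^cu-d^c\psi\wedge du)\wedge\Omega,\qquad d*\beta=dd^c\psi\wedge du\wedge\Omega .$$
The left side of (\ref{Id}) is $e^\psi(\beta\wedge*\beta-d^cu\wedge d*\beta)$, and (\ref{Id}) follows.

Multiply (\ref{Id}) by $\chi^2$ and integrate. By Stokes' theorem the left side is at most
$$2\int|\chi|\,|d\chi|\,|du|\,|\beta|\,e^\psi\leq\int\chi^2|\beta|^2e^\psi+\int|d\chi|^2|du|^2e^\psi .$$
The terms in $|\beta|^2$ cancel, leaving (\ref{Ineq}).
\end{proof}

Let $H$ be an equivariant harmonic map. Apply (\ref{Id}) with $\psi=0$ to each $H_j$ and sum. The form $\sum d^cH_j\wedge*dd^cH_j$ is $G$-invariant, so Stokes' theorem on $M$ gives $dd^cH=0$. That is, $H$ is pluriharmonic, as is well known \cite{Mok,KS97}. The form
$$\alpha_H=\sum_j dH_j\wedge d^cH_j=2i\sum_j\partial H_j\wedge\bar\partial H_j$$
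is semipositive and $G$-invariant. The {\it rank} of $H$ is the largest number of non-zero eigenvalues that $\alpha_H$ has at a point. Equivalently, it is the largest dimension of the span of the covectors $\partial H_j(x)$.

Inequality (\ref{Ineq}) will control $du$ only where $\alpha_H$ has two positive eigenvalues. The next lemma spreads this control over all of $X$.

\begin{lemma}\label{UC}
Let $A\subset B_r$ be an open ball and let $L,\epsilon>0$. There is a constant $C$ such that every smooth function $w$ on $B_{2r}$ with $|\Delta w|\leq L|dw|$ satisfies
$$\int_{B_r}|dw|^2\leq C\int_A|dw|^2+\epsilon\int_{B_{2r}}|dw|^2 .$$
\end{lemma}

\begin{proof}
Otherwise there are such functions $w_k$, with mean zero on $A$, for which
$$\int_{B_r}|dw_k|^2=1,\qquad\int_{B_{2r}}|dw_k|^2\leq1/\epsilon,\qquad\int_A|dw_k|^2\to0 .$$
They are bounded in $W^{1,2}_{loc}(B_{2r})$ and their Laplacians are bounded in $L^2$. So a subsequence converges weakly in $W^{2,2}_{loc}$ and strongly in $W^{1,2}_{loc}$. The limit $w$ satisfies $|\Delta w|\leq L|dw|$ almost everywhere and vanishes on $A$. By Aronszajn's unique continuation theorem (\cite{Ar57}, or \S 17.2 of \cite{Ho}), a solution of this inequality that vanishes on an open subset of a connected manifold is zero. But $\int_{B_r}|dw|^2=1$.
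\end{proof}

\begin{theorem}\label{Two}
If there is an equivariant harmonic map of rank at least $2$, then $G$ is semistable.
\end{theorem}

\begin{proof}
Let $H$ be such a map and put
$$\psi=\sqrt{1+\|H\|^2}.$$
The function $\|dH\|$ is $G$-invariant, so $|d\psi|$ is bounded by a constant $L$. The Hessian of $\xi\mapsto(1+\|\xi\|^2)^{1/2}$ is at least $(1+\|\xi\|^2)^{-3/2}$ times the identity. As $H$ is pluriharmonic, this gives $dd^c\psi\geq\psi^{-3}\alpha_H$. Since $e^t\geq t^3/2$ for $t\geq 1$,
\begin{equation}\label{Levi}
e^\psi dd^c\psi\geq\tfrac12\alpha_H .
\end{equation}
Choose an open ball $A\subset X$ and $c>0$ so that the second eigenvalue of $\alpha_H$ is at least $2c$ on $A$, and hence on $GA$. Choose $r$ with $A\subset B_r$ and $GB_r=X$. Let $m$ be the multiplicity of the family $\{gB_{2r}\}$.

Fix $F$, and let $u$ be the $\psi$-potential of an $F$-cover. By Theorem \ref{Crit}, it is enough to bound $E(u)$. The constants below do not depend on the cover.

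Let $0\leq\chi\leq1$ be a smooth function on $X$ that is $1$ outside $K$ and $0$ near the closure of $X-X'$. Apply (\ref{Ineq}) on $Z$ with the function $\chi\zeta_j$. Since $\int_Z|du|^2e^\psi$ is finite, we may let $j\to\infty$. Using (\ref{Eig}) and (\ref{Levi}) on the left, and Lemma \ref{Exist}(3) on the right, we obtain
\begin{equation}\label{Open}
c\,E(u;GA-K)\leq\int_Z|d\chi|^2|du|^2e^\psi\leq C_1 .
\end{equation}

The equation for $u$ gives $|\Delta u|\leq L|du|$. For $g\notin Q_{2r}$, each sheet over $gB_{2r}$ is an isometric copy of $B_{2r}$. Apply Lemma \ref{UC} with $\epsilon=1/(2m)$ on each of these sheets, and sum over the sheets and over $g$:
$$\sum_{g\notin Q_{2r}}E(u;gB_r)\leq Cm\,E(u;GA-K)+\tfrac12E(u).$$
The sets $gB_r$ on the left cover $X-K$ outside a fixed compact set. So the left side is at least $E(u)-C_2$, by Lemma \ref{Exist}(3). As $E(u)$ is finite, (\ref{Open}) gives $E(u)\leq2(CmC_1/c+C_2)$.
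\end{proof}

\section{Harmonic Maps of Rank One}\label{One}

Let $\tilde M$ be the universal cover of $M$, and let $\mathbb D$ be the unit disk with its hyperbolic metric. We regard equivariant harmonic maps also as maps on $\tilde M$.

We need the factorization theorem of J.-F. Mattei and R. Moussu \cite{MM80}. Let $\phi$ be a germ of a holomorphic function that vanishes at the origin and is not a proper power. The theorem says that every holomorphic germ $\eta$ with $d\eta\wedge d\phi=0$ is a holomorphic function of $\phi$.

\begin{lemma}\label{Factor}
Let $H:X\to\mathcal H$ be an equivariant harmonic map of rank one. Then there are a Riemann surface $D\in\{\mathbb C,\mathbb D\}$, a homomorphism $\tau:\Gamma\to{\rm Aut}(D)$, a $\tau$-equivariant holomorphic map $f:\tilde M\to D$ and a harmonic map $h:D\to\mathcal H$ such that
$$H=h\circ f,\qquad h\circ\tau(\gamma)=\rho(\gamma)\circ h\quad(\gamma\in\Gamma).$$
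\end{lemma}

\begin{proof}
Since $H$ is pluriharmonic, it is the real part of a holomorphic map $\Phi:\tilde M\to\mathcal H_{\mathbb C}=\mathcal H\otimes\mathbb C$. This map is unique up to a constant, so it is equivariant for an action of $\Gamma$ by complex affine isometries. Its coordinates satisfy $d\Phi_i\wedge d\Phi_j=0$. We may assume that $\Phi_1$ is not constant.

Fix $x\in\tilde M$ and write $\Phi_1-\Phi_1(x)=\phi^a$ near $x$, where $\phi$ is not a proper power. By Mattei--Moussu, $\Phi_j=\ell_j\circ\phi$ as germs. Restrict $\Phi$ to a disk through $x$ along which $\phi=t^b$. This shows that the $\ell_j$ are the coordinates of one holomorphic germ $\ell:(\mathbb C,0)\to\mathcal H_{\mathbb C}$. So $\Phi=\ell\circ\phi$ near $x$. If $\ell(t)=\ell(t')$ then $t^a=t'^a$. The roots of unity $\zeta$ with $\ell(\zeta t)\equiv\ell(t)$ form a group of some order $e$, and $\ell$ is an injective function of $t^e$ near $0$. Replacing $\phi$ by $\phi^e$, we may assume that $\ell$ is injective.

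Let $\Sigma$ be the set of injective holomorphic germs $(\mathbb C,0)\to\mathcal H_{\mathbb C}$, modulo reparametrization. Give it the charts $t\mapsto[\ell(t+\cdot)]$. Suppose two such germs $\ell$ and $\ell'$ satisfy $\ell(t_i)=\ell'(t_i')$ for non-zero sequences $t_i,t_i'\to0$. We claim they define the same point of $\Sigma$. Choose a linear functional that is non-constant on both, and reparametrize so that, up to a constant, it equals $t^{j}$ on $\ell$ and $t^{k}$ on $\ell'$. For some root of unity $\zeta$, the germs $\ell(t^k)$ and $\ell'(\zeta t^j)$ agree along a sequence, and hence identically. Injectivity gives $j=k$, and the claim follows.

The claim shows that $\Sigma$ is Hausdorff, so its components are Riemann surfaces. It also shows that the class $[\ell]$ found above depends only on $\Phi$ and $x$. Thus $x\mapsto[\ell]$ is a $\Gamma$-equivariant holomorphic map $\tilde M\to\Sigma$. Let $D$ be the universal cover of the component that contains its image, and let $f:\tilde M\to D$ be a lift. Let $h$ be the pull-back to $D$ of $[\ell]\mapsto{\rm Re}\,\ell(0)$. Then $h$ is harmonic and $H=h\circ f$. So $h$ and $f$ are non-constant, and $D$ is not the sphere. Each $\gamma\in\Gamma$ lifts to a unique $\tau(\gamma)\in{\rm Aut}(D)$ with $f\circ\gamma=\tau(\gamma)\circ f$. The last identity of the lemma holds on the open set $f(\tilde M)$, and therefore on $D$.
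\end{proof}

\begin{lemma}\label{Dense}
In Lemma \ref{Factor}, $D=\mathbb D$ and $\tau(\Gamma)$ is dense in $PSL_2(\mathbb R)$. Let $h'$ be any non-constant harmonic map from $\mathbb D$ to a Hilbert space, equivariant for $\tau$ and an isometric action of $\Gamma$. Then for some $c>0$,
\begin{equation}\label{Proper}
\|h'(z)-h'(w)\|^2=c\log\cosh\big(d(z,w)/2\big).
\end{equation}
In particular $h$ is injective, and so $\tau$ factors through $G$.
\end{lemma}

\begin{proof}
Let $\bar G$ be the group of permutations of $H(X)$ induced by $G$. It is infinite, since otherwise $H$ would descend to a non-constant harmonic map on a finite cover of $M$. It is also a quotient of $\Lambda=\tau(\Gamma)$. An infinite finitely generated virtually solvable group has a finite index subgroup that maps onto $\mathbb Z$. So by (H2), $\Lambda$ is not virtually solvable. Hence $D=\mathbb D$, and $\Lambda$ is discrete or dense in $PSL_2(\mathbb R)$.

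If $\Lambda$ is discrete, $f$ descends to a non-constant holomorphic map $M\to\mathbb D/\Lambda$. Its Stein factorization is a fibration. A general fiber lies over a point with trivial stabilizer, so the fiber group is contained in $\ker\tau$. It therefore maps trivially to the infinite group $\bar G$, contrary to (H3). So $\Lambda$ is dense.

The functions $\|h'(z)-h'(w)\|^2$ and $\|dh'\|^2$ are continuous and $\Lambda$-invariant, so they are $PSL_2(\mathbb R)$-invariant. The first is thus $\varphi(d(z,w))$ for some function $\varphi$, and the second is a positive constant $c_0$. Since $h'$ is harmonic, $\|h'-h'(0)\|^2$ has Laplacian $2c_0$. That is, $(\varphi'(r)\sinh r)'=2c_0\sinh r$, and integration gives (\ref{Proper}). Finally, if $\rho(\gamma)=1$ then $h\circ\tau(\gamma)=h$, and so $\tau(\gamma)=1$.
\end{proof}

\begin{lemma}\label{Second}
Suppose $\tau:G\to PSL_2(\mathbb R)$ has dense image. Then there are an element $t\in G$ with $\tau(t)$ elliptic and an equivariant harmonic map $H':X\to\mathcal H'$ such that $t$ has unbounded orbits in $\mathcal H'$.
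\end{lemma}

\begin{proof}
By Selberg's lemma, $\tau(G)$ has a torsion free subgroup of finite index. This subgroup is still dense, so it contains an elliptic element $\tau(t)$ of infinite order. Its eigenvalues $\mu^{\pm1}$ are not roots of unity. Let $k_0$ be the finitely generated field generated by $\mu$ and the matrix entries of $\tau(G)$. By Lemma 4.1 of \cite{Ti72}, $k_0$ embeds in a local field $k$ in which $|\mu|\neq1$. We may take $k$ to be $\mathbb C$ or non-archimedean. This gives an embedding of $\tau(G)$ in $PSL_2(k)$. So $G$ acts on a space $\mathcal T$, which is hyperbolic $3$-space or the Bruhat--Tits tree of $k$, and $t$ acts as a hyperbolic isometry.

We recall a standard affine action. If $\mathcal T$ is a tree, let $\mathcal H'$ be the space of square summable antisymmetric functions on its oriented edges. For vertices $x$ and $y$, let $c(x,y)$ be the unit flow along the geodesic from $x$ to $y$. Then $\|c(x,y)\|^2$ is proportional to $d(x,y)$.

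If $\mathcal T$ is hyperbolic space, let $\mathcal H'$ be the space of $L^2$ $1$-forms on the sphere $\partial\mathcal T$. Its norm is conformally invariant. Let $c(x,y)=d\log(\nu_x/\nu_y)$, where $\nu_x$ is the visual area form seen from $x$. For the points at heights $a>2$ and $1$ above the origin of the upper half-space, the ratio is $a^2(1+|z|^2)^2/(a^2+|z|^2)^2$. Hence $|c(x,y)|\geq1/|z|$ for $1\leq|z|\leq a/2$, and $\|c(x,y)\|^2\geq2\pi\log(a/2)$.

In both cases $c$ is equivariant for the natural orthogonal representation $\pi$ of $G$ on $\mathcal H'$. It satisfies $c(x,y)+c(y,z)=c(x,z)$, and $\|c(x,y)\|\to\infty$ as $d(x,y)\to\infty$. Fix $x_0$. The formula $g\cdot\xi=\pi(g)\xi+c(gx_0,x_0)$ defines an affine isometric action in which $t$ has unbounded orbits.

The representation $\pi$ has no almost invariant vectors. Indeed, a unit vector $\xi$ defines a probability measure $|\xi|^2$ on the compact space $\mathcal T\cup\partial\mathcal T$, and almost invariant vectors would yield a $G$-invariant probability measure in the limit. Being $t$-invariant, this measure would be supported on the two fixed points of $t$. Then $\tau(G)$ would preserve a set of one or two points of $\mathbb P^1(k)$, and so would be virtually solvable. This is impossible for a dense subgroup of $PSL_2(\mathbb R)$.

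It follows that sections $\eta$ of the flat Hilbert bundle on $M$ defined by $\pi$ satisfy a Poincar\'e inequality $\int_M\|\eta\|^2\leq C\int_M\|d\eta\|^2$. Choose any smooth equivariant map $H_0:X\to\mathcal H'$. Then $\int_M\|d(H_0+\eta)\|^2$ is a coercive quadratic function of $\eta$ on the Hilbert space of $W^{1,2}$ sections. Its minimizer gives the harmonic map $H'=H_0+\eta$.
\end{proof}

\begin{theorem}\label{Raise}
If there is a non-constant equivariant harmonic map, then there is one of rank at least $2$.
\end{theorem}

\begin{proof}
Suppose $H:X\to\mathcal H$ has rank one. Lemmas \ref{Factor} and \ref{Dense} give $\tau:G\to PSL_2(\mathbb R)$ with dense image, and an equivariant map $h:\mathbb D\to\mathcal H$. Take $t$ and $H'$ from Lemma \ref{Second}. The element $\tau(t)$ fixes a point of $\mathbb D$, so $t$ fixes a point of $\mathcal H$. On the other hand $t$ has unbounded orbits in $\mathcal H'$, and in particular $H'$ is not constant.

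Suppose $H\oplus H'$ has rank one. Apply Lemmas \ref{Factor} and \ref{Dense} to it. We obtain an action $\tau'$ on $\mathbb D$ and an equivariant harmonic map $(h_1,h_2):\mathbb D\to\mathcal H\oplus\mathcal H'$. Both components are non-constant, so both satisfy (\ref{Proper}). Since $t$ has bounded orbits in $\mathcal H$, it has bounded orbits in $\mathbb D$ under $\tau'$. Therefore it has bounded orbits in $\mathcal H'$, a contradiction. So $H\oplus H'$ has rank at least $2$.
\end{proof}

\section{The Proof of the Main Theorem}\label{MThm}

\noindent{\bf Proof of Theorem \ref{Quot}:}
Suppose $\rho$ does not virtually factor through a curve. By Proposition \ref{Reduce} we may assume (H1), (H2) and (H3). If, for every $F$, the $0$-potentials of the $F$-covers have bounded energy, then $G$ is semistable by Theorem \ref{Crit}. Otherwise Proposition \ref{Limit} provides a non-constant equivariant harmonic map. Theorem \ref{Raise} then provides one of rank at least $2$, and $G$ is semistable by Theorem \ref{Two}. $\Box$

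\bigskip

\noindent{\bf Proof of Theorem \ref{Main}:}
Apply Theorem \ref{Quot} to the identity map of $G=\pi_1(M)$. If it virtually factors through a curve, then a finite index subgroup of $G$ maps onto a closed $2$-orbifold group with finite kernel. So $G$ is semistable in this case too. $\Box$

\bigskip

\noindent{\bf Proof of Corollary \ref{Cor}:}
(1) By Theorem \ref{Quot} we may assume that the quotient map virtually factors through a curve. Then a finite index subgroup of $G$, modulo a finite normal subgroup, is a quotient of a closed $2$-orbifold group $\Pi$. A finite index subgroup of the K\"ahler group maps onto $\Pi$, so the hypothesis shows that $\Pi$ is not hyperbolic. Hence $\Pi$ is virtually abelian and $G$ is semistable.

(2) Let $G=\pi_1(M_0)$ with $M_0$ normal and projective, and let $\nu:M\to M_0$ be a projective resolution of singularities. The map $\nu$ is proper and has connected fibers. So $\rho=\nu_*$ is onto, and its kernel is normally generated by the images of the fundamental groups of the fibers of $\nu$. By Theorem \ref{Quot}, after passing to finite covers of $M_0$ and $M$, we may assume there is a fibration $q:M\to S$ whose fiber group has finite image $R$ in $G$. Let $\Pi$ be the orbifold fundamental group of $S$. Then $G/R$ is the quotient of $\Pi$ by the normal closure of the images of the fundamental groups of the fibers of $\nu$.

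If some fiber of $\nu$ maps onto $S$, it contains a curve that maps onto $S$. The fundamental group of the normalization of this curve has image of finite index in $\Pi$, so $G$ is finite. Otherwise each fiber of $\nu$ lies in a fiber of $q$, and its fundamental group maps into the finite cyclic local group of a point of $S$. Then $G/R$ is obtained from $\Pi$ by lowering the orders of cone points. So it is again a closed $2$-orbifold group, and $G$ is semistable.

(3) Combine Theorems \ref{Main} and \ref{HM}.

In each case $H^2(G;\mathbb ZG)$ is free abelian by \cite{GM85}. $\Box$

\end{document}
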